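\documentclass[11pt]{amsart}
\usepackage{amssymb}


\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\bo}{\partial \Omega}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}[1]{\begin{equation}\label{#1}}
\newcommand{\ee}{\end{equation}}

\title[Lipschitz stable recovery of the elastic parameters]{Lipschitz stable recovery of the density and the Lam\'e parameters from the hyperbolic DN map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider isotropic elastic waves in a bounded domain in $\R^3$. We prove that if the p-wave speed is non-trapping, then the Dirichlet-to-Neumann map determines the density and both Lam\'e parameters with Lipschitz stability in a negative Sobolev norm, and with H\"older stability of any exponent less than one in $C^l$. No foliation, convexity or absence of conjugate points is required, and there is no condition on the s-wave speed. The estimate extends to local data under a visibility condition, which also admits some media with trapped rays.
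\end{abstract}
\maketitle

\section{Introduction}
Let an isotropic elastic body with density $\rho$ and Lam\'e parameters $\lambda$, $\mu$ fill a smooth bounded domain $\Omega$. If two such bodies have nearly the same Dirichlet-to-Neumann (DN) map, on the whole boundary or on a part of it, how close must their parameters be? The question comes from seismology, where uniqueness with a logarithmic modulus of continuity is of limited use. Stefanov, Uhlmann and Vasy \cite{SUV} recovered the two wave speeds from the singularities of the DN map in regions having a strictly convex foliation. They remarked that this recovery should be stable, and they left the density aside. Our aim is to recover all three parameters stably, under much weaker geometric conditions.

For the scalar wave equation, uniqueness needs no geometric conditions, by the boundary control method \cite{Belishev, BK}. The known H\"older estimates do need them. They are derived from waves transmitted through the medium, and so they rest on the stability of a geodesic ray transform. See \cite{SU05, BD} for simple metrics, \cite{BZ} for certain speeds with fold caustics, and \cite{SUV16} for metrics with a convex foliation. Assuming exact controllability, Liu and Oksanen \cite{LO} obtained a Lipschitz estimate for the low frequencies of the speed. We know of no H\"older estimate for general non-trapping speeds, even in the scalar case.

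For elastic waves, Rachele recovered the jets of the parameters at the boundary \cite{R1}, the speeds when they are simple \cite{R2}, and the density under further conditions \cite{R3}. Under the foliation condition of \cite{SUV}, the density was recovered by Bhattacharyya \cite{Bh} where $\lambda\ne2\mu$, and by Zhai \cite{Zhai} without that restriction. Uniqueness with full data is now known in general. It was proved for the static problem in \cite{OpenAI, DD}, and for the time-harmonic and the dynamic problems by Diao, Dong, Durdiev and Zhou \cite{DDDZ}. The stability obtained along those lines, for the static problem, is logarithmic \cite{DD2}.

Here we prove a Lipschitz estimate for $(\rho,\lambda,\mu)$ whenever the p-wave speed is non-trapping. This includes the simple speeds and the speeds having a strictly convex function. The estimate also holds for local data, if the media differ only in a region visible from the accessible part of the boundary, and for some media with a waveguide, where travel times do not determine the speed at all.

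Instead of transmitted waves, we use the waves reflected by the difference of the two media. It is classical that, after linearization, reflections at several angles see the singularities of all three parameters \cite{Beylkin, BB}. The difficulty is that the incident and the reflected rays may meet more than once. The resulting artifacts are usually excluded by a travel time injectivity condition \cite{NS, KSV} or by genericity \cite{Stolk}. Our main observation is that at a given time frequency, backscattering probes the highest possible spatial frequency, and along a ray which is not closed, all other encounters probe strictly lower ones. In a suitable norm of large negative order, the artifacts can therefore be absorbed.

The low frequencies are handled by compactness, in the spirit of \cite{SU09}. This requires injectivity of the linearized problem on distributions, and uniqueness for the nonlinear one. We prove both at once with complex geometric optics; for full data, the nonlinear statement is contained in \cite{DDDZ}. We use a reduction of the type in \cite{ER}, and Eskin's Liouville argument on the complex null cone \cite{Eskin}, which was adapted to elasticity in \cite{DD, DDDZ}, see also \cite{OpenAI}. Letting the frequency grow with the complex parameter reduces this step to one scalar equation.

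\section{Main Result}
Let $\Omega\subset\R^3$ be a bounded domain with a smooth connected boundary. A \emph{medium} is a triple $m=(\rho,\lambda,\mu)$ of positive functions in $C^\infty(\bar\Omega)$. Its elasticity operator and its speeds are
\[
Lu=\nabla(\lambda\nabla\cdot u)+2\nabla\cdot(\mu\,\d^su),\qquad c_p=\sqrt{(\lambda+2\mu)/\rho},\qquad c_s=\sqrt{\mu/\rho},
\]
where $(\d^su)_{ij}=(\partial_iu_j+\partial_ju_i)/2$. Dot products and pairings are bilinear throughout. The \emph{wave with data} $b\in C_0^\infty(\R\times\bo;\C^3)$ is the solution of
\be{wave}
\rho u_{tt}-Lu=0\ \text{ in $\R\times\Omega$},\qquad u|_{\R\times\bo}=b,\qquad u=0\ \text{ for $t\ll0$}.
\ee
The DN map $\Lambda$ sends $b$ to the traction $\lambda(\nabla\cdot u)\mathbf n+2\mu(\d^su)\mathbf n$ on $\bo$, where $\mathbf n$ is the exterior unit normal.

Fix a non-empty open set $\Gamma\subset\bo$, where the measurements are made, and a compact set $K\subset\Omega\cup\Gamma$, where the medium is unknown. The full data problem corresponds to $\Gamma=\bo$, $K=\bar\Omega$. For an integer $a\ge0$ and $T>0$, we measure the error in the data by
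\be{norm}
\|\Lambda_1-\Lambda_2\|_{a,T}=\sup\Big|\int_{\R\times\bo}(\Lambda_1-\Lambda_2)b_1\cdot b_2\,\d t\,\d S\Big|,
\ee
where the supremum is over $b_j\in C_0^\infty((0,T)\times\Gamma)$ with $\|b_j\|_{C^a}\le1$. Up to a constant, this is bounded by the operator norm $H_0^a\to H^{-a}$ on $(0,T)\times\Gamma$. The larger $a$ is, the weaker the norm is.

Extend $m$ to a smooth positive triple on $\R^3$, constant outside a ball. Below, geodesics are unit speed geodesics of the metric $g=c_p^{-2}\d x^2$.

\begin{definition}\label{def1}
A pair $(y,n)\in\bar\Omega\times S^2$ is visible from $\Gamma$ if there are $\ell>0$ and geodesics $\gamma_1,\gamma_2:[-\ell,\ell]\to\R^3$, possibly equal, with $\gamma_1(0)=\gamma_2(0)=y$, such that
\begin{itemize}
\item[(i)] $\gamma_j(-\ell)\notin\bar\Omega$, and $\gamma_j$ meets $\bo$ only at points of $\Gamma$, for $j=1,2$;
\item[(ii)] $\dot\gamma_1(0)+\dot\gamma_2(0)$ is a non-zero real multiple of $n$;
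\item[(iii)] if $t\neq0$ and $\gamma_1(t)=\gamma_2(-t)$, then $|\dot\gamma_1(t)+\dot\gamma_2(-t)|_g<|\dot\gamma_1(0)+\dot\gamma_2(0)|_g$.
\end{itemize}
The set $K$ is visible from $\Gamma$ if every pair in $K\times S^2$ is.
\end{definition}

Differences of media are always extended by zero outside $\bar\Omega$.

\begin{theorem}\label{thm1}
Let $K$ be visible from $\Gamma$ in the medium $m$, and let $a\ge0$. Then there is $N$ such that the estimate
\be{lip}
\|m_1-m_2\|_{H^{-N}(\R^3)}\le C\|\Lambda_1-\Lambda_2\|_{a,T}
\ee
holds for media with $\supp(m_1-m_2)\subset K$ in the following two situations.

\textup{(a)} There are $k$, $\eps>0$, $T$ and $C$ such that \eqref{lip} holds whenever $\|m_j-m\|_{C^k(\bar\Omega)}\le\eps$, $j=1,2$.

\textup{(b)} For every set $\mathcal M$ of media which is compact in $C^\infty(\bar\Omega)$, there are $T$ and $C$ such that \eqref{lip} holds for $m_1=m$ and $m_2\in\mathcal M$.
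\end{theorem}

In part (b), $m_2$ need not be close to $m$, and it is subject to no geometric condition. We call $c_p$ \emph{non-trapping} if no complete geodesic lies in $\bar\Omega$. This makes $\bar\Omega$ visible from $\bo$, with $\gamma_1=\gamma_2$, see Lemma~\ref{lem_nt}. We get the following.

\begin{corollary}\label{cor1}
Let $\Gamma=\bo$, let the p-wave speed of $m_1$ be non-trapping, and let $a$ and $\mathcal M$ be as above. Then there are $N$, $T$ and $C$ such that \eqref{lip} holds for all $m_2\in\mathcal M$. Moreover, for every $l$ and every $\vartheta\in(0,1)$,
\[
\|m_1-m_2\|_{C^l(\bar\Omega)}\le C_{l,\vartheta}\|\Lambda_1-\Lambda_2\|_{a,T}^\vartheta,\qquad m_2\in\mathcal M.
\]
\end{corollary}

The time $T$ and the constant $C$ come from a compactness argument and are not explicit. Unlike \cite{SUV}, we use $\Lambda$ itself and not only its singularities. Examples with local data and with trapping are in section~\ref{sec_ex}.

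\section{Preliminaries}
\subsection{An integral identity}
Let $f=(f_\rho,f_\lambda,f_\mu)$ be a triple of distributions supported in $\bar\Omega$. It acts on triples of functions in $C^\infty(\bar\Omega)$ through any smooth extension. For smooth $u_1$, $u_2$ vanishing for $t\ll0$, set
\be{B}
B_f(u_1,u_2)=\int_\R\langle f,Q(t)\rangle\,\d t,
\ee
where
\[
Q(t)=\big((\partial_tu_1)(t)\cdot(\partial_tu_2)(-t),\ \ \nabla\cdot u_1(t)\,\nabla\cdot u_2(-t),\ \ 2\,\d^su_1(t):\d^su_2(-t)\big).
\]
This form is symmetric in $u_1$, $u_2$.

\begin{lemma}\label{lem_id}
If $u_j$ is the wave with data $b_j$ in the medium $m_j$, then
\[
B_{m_1-m_2}(u_1,u_2)=\int_{\R\times\bo}\big((\Lambda_1-\Lambda_2)b_1\big)(t)\cdot b_2(-t)\,\d t\,\d S.
\]
\end{lemma}

\begin{proof}
By Green's formula in $\R\times\Omega$, we have $B_{m_1}(u_1,v)=\int(\Lambda_1b_1)(t)\cdot b_2(-t)$ for every smooth $v$ with trace $b_2$ which vanishes for $t\ll0$. Taking $v$ to be a wave in $m_1$, we see that the right-hand side is symmetric in $b_1$, $b_2$. The same is true for $m_2$, and it remains to subtract.
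\end{proof}

\subsection{A wave packet norm}
Write $|\xi|_y=c_p(y)|\xi|$, where $c_p$ belongs to the fixed medium $m$, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Choose a real and even $\chi\in C_0^\infty(\R^3)$ equal to $1$ on the unit ball. Let $P_\zeta$ be the Fourier multiplier with symbol $\chi_\zeta(\eta)=\chi((\eta-\zeta)/\langle\zeta\rangle^{1/2})$. For an integer $s\ge0$, set
\be{s}
\|f\|_s=\sup_{y,\zeta\in\R^3}(1+|\zeta|_y)^{-s}|P_\zeta f(y)|.
\ee
This is finite for bounded $f$. For $\varphi$ in the Schwartz space $\mathcal S$, and $h>0$, put
\[
\varphi^h_{y,\xi}(x)=h^{-3/2}e^{\i\xi\cdot(x-y)/h}\varphi\big((x-y)/\sqrt h\big).
\]

\begin{lemma}\label{lem_wp}
Let $f$ be supported in $K$, with $\|f\|_s\le1$.

\textup{(a)} We have $\|f\|_{H^{-s-2}}\le C_s$.

\textup{(b)} For each $\delta>0$ there is a continuous seminorm $\mathsf p$ on $\mathcal S$, independent of $s$, such that for $\delta\le|\xi|\le1/\delta$,
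\[
h^s|\langle f,\varphi^h_{y,\xi}\rangle|\le\mathsf p(\varphi)|\xi|_y^s+o(1)\quad\text{as $h\to0$}.
\]
For $s$ fixed, the remainder is uniform in $f$, $y$, $\xi$, and in $\varphi$ in bounded subsets of $\mathcal S$.
\end{lemma}

\begin{proof}
If $\phi\in\mathcal S$ and $\chi_\zeta=1$ on $\supp\hat\phi$, then $\langle f,\phi\rangle=\langle P_{-\zeta}f,\phi\rangle$, so
\be{wp1}
|\langle f,\phi\rangle|\le\int(1+|\zeta|_x)^s|\phi(x)|\,\d x.
\ee
Let $\omega(\cdot-j)$, $j\in\mathbf Z^3$, be a smooth partition of unity with $\omega$ supported in the unit ball. Use it to decompose the Fourier transform of $\psi(x)e^{-\i x\cdot\zeta}$, where $\psi\in C_0^\infty$ equals $1$ near $K$. The $j$-th piece is $O(\langle j+\zeta\rangle^{-\infty})$ in $L^1$. By \eqref{wp1}, $|\hat f(\zeta)|\le C_s\langle\zeta\rangle^s$, which gives (a).

For (b), let $\eps=\sqrt{\delta/2}$ and $\hat\varphi_j=\omega(\cdot/\eps-j)\hat\varphi$. The sum of the $\varphi_j$ with $|j|>h^{-1/4}$ is $O(h^\infty)$ in $\mathcal S$, and it is negligible by (a). Let $|j|\le h^{-1/4}$. The Fourier transform of $(\varphi_j)^h_{y,\xi}$ is supported within a distance $\eps h^{-1/2}$ from $\zeta_j=\xi/h+\eps jh^{-1/2}$. For small $h$ we have $|\zeta_j|\ge\delta/(2h)$, so $\chi_{\zeta_j}=1$ there. Since $c_p$ is bounded and Lipschitz, \eqref{wp1} gives
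\[
h^s|\langle f,(\varphi_j)^h_{y,\xi}\rangle|\le\int\big(|\xi|_y+Ch^{1/4}\langle X\rangle\big)^s|\varphi_j(X)|\,\d X.
\]
Summing over $j$, we get (b) with $\mathsf p(\varphi)=\sum_j\|\varphi_j\|_{L^1}$.
\end{proof}

We will also use the inversion formula for the windowed Fourier transform. If $\psi,G\in\mathcal S$, $G\ne0$, and $G_{p,q}(X)=e^{\i q\cdot(X-p)}G(X-p)$, then
\be{gabor}
\psi=\int_{\R^6}V(p,q)G_{p,q}\,\d p\,\d q,\qquad V(p,q)=(2\pi)^{-3}\|G\|_{L^2}^{-2}\int\psi\,\overline{G_{p,q}}\,\d X.
\ee
Here $V\in\mathcal S(\R^6)$, and the first integral converges in $\mathcal S$.

\subsection{Cauchy--Riemann systems}\label{sec_CR}
Let $\theta\in\C^3\setminus0$, $\theta\cdot\theta=0$, and set $D=\theta\cdot\nabla$. In the coordinates $w=\theta\cdot x/|\theta|^2\in\C$ and $x'=(\Re\theta\times\Im\theta)\cdot x\in\R$, we have $D=\partial_{\bar w}$. A \emph{cylinder} is a set of the form $\{|w|<R\}$. The next lemma is standard, see \cite{Eskin}.

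\begin{lemma}\label{lem_CR}
Let $A(w,p)$ be a smooth square matrix on $\C\times\R^d$. Given $R$ and $p_0$, the equation $\partial_{\bar w}F=AF$ has a smooth invertible solution for $|w|<R$ and $p$ near $p_0$.
\end{lemma}

\begin{proof}
For $p=p_0$, there is such a solution on $\C$ because holomorphic vector bundles on $\C$ are trivial. Factoring it out, we may assume that $A(\cdot,p_0)=0$. Cut off $A$ outside a larger disk. For $p$ near $p_0$, the equation $F=I+(\pi w)^{-1}*(AF)$ is then solved by a Neumann series in $L^\infty$. The solution is close to $I$ and smooth in $p$, and it is smooth in $w$ by ellipticity.
\end{proof}

We apply this with $x'$ among the parameters. There are two immediate consequences. A system $Dv=Av+v_0$, with $v_0$ smooth in a cylinder, has a smooth solution in any narrower cylinder; one uses the Cauchy transform and a partition of unity in $x'$. Also, a distribution solving $Dv=Av$ in $\R^3$ and vanishing for large $|w|$ is zero, because $F^{-1}v$ is holomorphic in $w$.

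\section{Geometric optics for the elastic wave equation}
\subsection{Complex geometric optics with a growing frequency}
Let $\kappa\in\C$ and $\nu=\lambda+\mu$. For a medium extended to $\R^3$, introduce the scalar operators
\be{M}
\begin{gathered}
M_+=\nu D+2D\circ\mu+\kappa\rho,\qquad M_-=D\circ\nu+2\mu D+\kappa\rho,\\
S=D\circ\nu D-M_-\circ\nu^{-1}M_+.
\end{gathered}
\ee
Replacing $\theta$ by $-\theta$ turns $M_\pm$ into the transpose $M_\mp^t$, and $S$ into $S^t$.

\begin{lemma}\label{lem_cgo}
Let $\beta$ be a smooth solution of $S\beta=0$ in a cylinder containing $\bar\Omega$, and let $\sigma=-\nu^{-1}M_+\beta$. For every $l$ and large $\tau$, there are solutions
\[
v=e^{\tau\theta\cdot x}(\beta_\tau\theta+\tau^{-1}r_\tau)
\]
of $(L+\kappa\tau\rho)v=0$ near $\bar\Omega$ such that in $C^l(\bar\Omega)$, as $\tau\to\infty$, $r_\tau$ converges, $\beta_\tau\to\beta$ and $\theta\cdot r_\tau\to\sigma$.
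\end{lemma}

\begin{proof}
For a vector field $r$ and a function $\psi$, we have $(L+z\rho)(r+\nabla\psi)=\nabla E_1+E_2$, where
\begin{align*}
E_1&=(\lambda+2\mu)\Delta\psi+2\nabla\mu\cdot\nabla\psi+\nu\nabla\cdot r+z\rho\psi,\\
E_2&=\mu\Delta r+2(\d^sr)\nabla\mu-(\nabla\cdot r+2\Delta\psi)\nabla\mu-2(\nabla^2\mu)\nabla\psi+z(\rho r-\psi\nabla\rho).
\end{align*}
After a multiplication by an invertible triangular matrix, $E_1=E_2=0$ becomes a system $\mathcal P(r,\psi)=0$ with principal part $\Delta$, in which $z$ appears only in the zero order term. Take $z=\kappa\tau$ and look for $(r,\psi)=e^{\tau\theta\cdot x}((R,\beta)+O(\tau^{-1}))$. The terms of order $\tau$ give
\begin{align}
&2(\lambda+2\mu)D\beta+(2D\mu+\kappa\rho)\beta+\nu\,\theta\cdot R=0,\label{T1}\\
&2\mu DR+(R\cdot\nabla\mu)\theta+(D\mu+\kappa\rho)R\label{T2}\\
&\qquad\qquad-(\theta\cdot R+4D\beta)\nabla\mu-\beta(2\nabla D\mu+\kappa\nabla\rho)=0.\notag
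\end{align}
Suppose that $\theta\cdot R=\sigma-D\beta$. Then the left-hand side of \eqref{T1} is $\nu\sigma+M_+\beta=0$. The dot product of $\theta$ with the left-hand side of \eqref{T2} is
\[
M_-\sigma+D(\nu D\beta)-D(\nu\sigma+M_+\beta)=S\beta=0.
\]
We therefore write $R=(\sigma-D\beta)\bar\theta/|\theta|^2+R'$, with $\theta\cdot R'=0$. Then \eqref{T2} is an inhomogeneous Cauchy--Riemann system for $R'$ in the complex plane $\{\theta\cdot R'=0\}$. It is solvable by section~\ref{sec_CR}, and so are the transport equations for the lower order terms. This gives approximate solutions with errors $e^{\tau\theta\cdot x}O(\tau^{-j})$ in $C^\infty$, for any $j$, in a bounded neighborhood $U$ of $\bar\Omega$.

To remove the error, we use the Carleman estimate with a convexified weight \cite{DKSU}. If $\phi=\Re\theta\cdot x$ and $\Phi=\tau\phi+M\phi^2/2$, then for $M\geq 1$, $\tau\ge\tau_0(M)$ and $u\in C_0^\infty(U)$,
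\[
\sqrt M\big(\tau\|e^\Phi u\|+\|e^\Phi\nabla u\|\big)\le C\|e^\Phi\Delta u\|,
\]
with $L^2$ norms, and with $C$ independent of $M$. For $M$ large, we can replace $\Delta$ by $\mathcal P^t$. By duality, $\mathcal P$ has a right inverse on $e^{\tau\phi}L^2(U)$, bounded uniformly in $\tau$. By interior elliptic estimates, the correction is $e^{\tau\theta\cdot x}O(\tau^{-1})$ in $C^{l+1}(\bar\Omega)$ if $j$ is large enough. Then $v=\tau^{-1}(r+\nabla\psi)$ has the required form, with $r_\tau\to R+\nabla\beta$.
\end{proof}

\subsection{Gaussian beams and their reflections}
We recall the Gaussian beams for p-waves, see \cite{UZ}, and \cite{Ralston} for the method. Let $\gamma:[-\ell,\ell]\to\R^3$ be a geodesic with $\gamma(0)=y$, and let $\xi(t)=g\dot\gamma(t)$. For every $l$, there is a finite sum
\be{beam}
u^h=e^{\i\phi/h}(a_0+ha_1+\cdots)\quad\text{with}\quad(\rho\partial_t^2-L)u^h=O(h^l)\ \text{ in $C^l$}.
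\ee
The amplitudes are supported in an arbitrarily thin tube around the ray $x=\gamma(t)$, in which $\Im\phi\ge|x-\gamma(t)|^2/C$. On the ray, $\phi=0$, $\partial_t\phi=-1$, $\nabla\phi=\xi(t)$, and $a_0$ is parallel to $\xi(t)$. We normalize by
\[
\phi(0,x)=\xi(0)\cdot(x-y)+\i|x-y|^2/2,\qquad a_0(0,y)=\xi(0)/|\xi(0)|.
\]
The Taylor coefficients of $\phi$ and $a_j$ along the ray are found from ODEs and algebraic equations, so they depend continuously on the medium and on $(y,\xi(0))$. On the ray, $a_0$ and the Hessian of $\phi$ do not depend on $l$.

The next proposition is the main step. It says that a perturbation which is nearly invisible cannot attain its norm \eqref{s} at high frequencies.

\begin{proposition}\label{prop}
Let $K$ be visible from $\Gamma$ in the medium $m$, and let $a\ge0$. There is $s$ with the following property. Let $m_{1,k}$ and $m_{2,k}$ converge to $m$ in $C^\infty(\bar\Omega)$. Let $f_k$ be real and supported in $K$, with $\|f_k\|_s\le1$. Assume that the waves $u_j$ in $m_{j,k}$ with data $b_j\in C_0^\infty((-k,k)\times\Gamma)$ satisfy
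\be{small}
|B_{f_k}(u_1,u_2)|\le\eps_k\|b_1\|_{C^a}\|b_2\|_{C^a},\qquad\eps_k\to0.
\ee
Then for all sequences $y_k$, $\zeta_k$ with $|\zeta_k|\to\infty$,
\be{high}
\limsup_{k\to\infty}|\zeta_k|_{y_k}^{-s}|P_{\zeta_k}f_k(y_k)|\le1/4.
\ee
\end{proposition}

\begin{proof}
Extend $m_{j,k}$ to $\R^3$ so that they still converge to $m$. If $y_k$ stays away from $K$, then $P_{\zeta_k}f_k(y_k)\to0$ by Lemma~\ref{lem_wp}(a). We may thus assume that $y_k\to y\in K$ and $\zeta_k/|\zeta_k|\to n$. Since $K\times S^2$ is compact, it suffices to prove the following. Each $(y_0,n_0)\in K\times S^2$ has a neighborhood, and constants $C$ and $\varkappa<1$, such that for $(y,n)$ in that neighborhood and every $s\ge2a$, the left-hand side of \eqref{high} is at most $C\varkappa^s$. Below, the constants $C$ are independent of $s$, and locally uniform in $(y,n)$ by continuity. The terms $o(1)$ may depend on $s$.

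\smallskip
\emph{Step 1. The rays.} Take a pair of geodesics as in Definition~\ref{def1} for $(y_0,n_0)$. Since $f_k$ is real, we may change the sign of $\zeta_k$, and so we may assume that the multiple in (ii) is positive. The two directions at $y_0$ are then $\cos\alpha_0\,n_0\pm\sin\alpha_0\,e_0$, with a unit $e_0\perp n_0$ and $0\le\alpha_0<\pi/2$. For a pair of geodesics with covectors $\xi_j(t)$, put
\[
d(t)=\gamma_1(t)-\gamma_2(-t),\qquad\eta(t)=\xi_1(t)+\xi_2(-t).
\]
For our pair, $d$ and $\dot d$ have no common zeros. Otherwise, $\gamma_1(t)=\gamma_2(-t)$ for all $t$, contrary to (ii). At a zero of $d$, we have $\eta=g\dot d$. By (iii) and compactness, there are $t_0,\delta>0$ and $\varkappa<1$ such that
\be{g1}
|d(t)|\ge\delta|t|\quad\text{for $|t|\le t_0$},
\ee
and such that for $t_0\le|t|\le\ell$,
\be{g2}
|d(t)|\le\delta\quad\Longrightarrow\quad|\dot d(t)|\ge\delta\ \text{ and }\ \delta\le|\eta(t)|_{\gamma_1(t)}\le\varkappa|\eta(0)|_{\gamma_1(0)}.
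\ee
We can choose the constants so that \eqref{g1}, \eqref{g2} and (i) hold for all nearby pairs with $\gamma_1(0)=\gamma_2(0)$, where $\gamma_1$ and $\gamma_2$ may be geodesics of two different media close to $m$.

Fix three distinct angles in $(0,\pi/2)$, close enough to $\alpha_0$, and let $\alpha$ be one of them. Set $n_\pm=\cos\alpha\,n\pm\sin\alpha\,e$, where $e\perp n$ is a unit vector close to $e_0$, and
\[
h=h_k=2\cos\alpha/|\zeta_k|_{y_k}\to0.
\]
Given a bounded sequence $(p_k,q_k)$ in $\R^6$, let
\be{shift}
y_k'=y_k+\sqrt h\,p_k,\qquad\xi_k'=h\zeta_k+\sqrt h\,q_k.
\ee
Then $\xi_k'\to(n_++n_-)/c_p(y)$. Since $n_+$ and $n_-$ are linearly independent, the implicit function theorem lets us write $\xi_k'=\xi_1+\xi_2$, where $\xi_j$ is a unit covector at $y_k'$ for the p-wave metric of $m_{j,k}$, and the directions of $\xi_1$, $\xi_2$ tend to $n_+$, $n_-$. From now on, $\gamma_j$ is the geodesic of $m_{j,k}$ issued from $(y_k',\xi_j)$. Note that $|\eta(0)|_{y_k'}\to2\cos\alpha$.

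\smallskip
\emph{Step 2. The waves.} Let $u_j^h$ be the beam \eqref{beam} along $\gamma_j$, in a thin enough tube. By (i), it vanishes near $\bo\setminus\Gamma$, and it vanishes near $\bar\Omega$ for $t\le-\ell+2\eps$, with some $\eps>0$. Let $b_j$ be its trace on $\bo$, cut off smoothly between $t=\ell-\eps$ and $t=\ell$, and let $u_j$ be the wave with data $b_j$. By energy estimates, $u_j-u_j^h$ is smaller than a given power of $h$, in a given $C^r$ norm on $[-\ell,\ell-\eps]\times\bar\Omega$, if $l$ is large. The integrand in \eqref{B} vanishes for $|t|\ge\ell-2\eps$. By Lemma~\ref{lem_wp}(a), replacing $u_j$ by $u_j^h$ changes $B_{f_k}$ by $o(1)$. Since $\|b_j\|_{C^a}=O(h^{-a})$ and $s\ge2a$, \eqref{small} yields
\be{B0}
h^s\int_{-\ell}^\ell\langle f_k,Q(t)\rangle\,\d t\to0,
\ee
where $Q$ is now formed from the two beams.

\smallskip
\emph{Step 3. The main reflection.} For $|t|\le t_0$, $Q$ has the phase $\phi_1(t,x)+\phi_2(-t,x)$. This phase vanishes at $(0,y_k')$, and its differential there is $\xi_k'\cdot\d x$. By \eqref{g1}, its imaginary part is bounded below by a positive multiple of $t^2+|x-y_k'|^2$ on $\supp Q$. The amplitude of $h^2Q$ at $(0,y_k')$ tends to
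\be{A}
A_\alpha=-\big(\cos2\alpha,\ c_p^{-2}(y),\ 2c_p^{-2}(y)\cos^22\alpha\big),
\ee
because $n_+\cdot n_-=\cos2\alpha$. Substitute $t=\sqrt h\,t'$ and $x=y_k'+\sqrt hX$, and integrate in $t'$. By dominated convergence,
\be{main}
\int_{|t|\le t_0}Q(t)\,\d t=(\Phi_k)^h_{y_k',\xi_k'},\qquad\Phi_k\to GA_\alpha\ \text{ in $\mathcal S$}.
\ee
Here $G(X)=\int e^{\i\phi_0(t',X)}\d t'$, and $\phi_0$ is the limit of the quadratic part of the phase. Since $\Im\phi_0$ is positive definite, $G$ is a non-zero Gaussian. It depends neither on $s$ nor on $(p_k,q_k)$.

\smallskip
\emph{Step 4. The other encounters.} Let $t_0\le|t|\le\ell$. The tubes are thin, so $Q(t)=0$ unless $|d(t)|\le\delta$. The first derivatives of the beams have the form
\[
h^{-1}e^{\i\xi_j(t)\cdot(x-\gamma_j(t))/h}\,U_{j,k}\big(t,(x-\gamma_j(t))/\sqrt h\big),
\]
where $U_{j,k}(t,\cdot)$ converge in $\mathcal S$, uniformly in $t$, to Gaussians independent of $s$. Therefore
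\[
Q(t)=h^{-1/2}(\varphi_t)^h_{\gamma_1(t),\eta(t)},
\]
where $\varphi_t(X)$ is, up to a constant of modulus one, a fixed bilinear expression in $U_{1,k}(t,X)$ and $U_{2,k}(-t,X+d(t)/\sqrt h)$. The functions $\langle d(t)/\sqrt h\rangle^2\varphi_t$ form a bounded set in $\mathcal S$, and their seminorms $\mathsf p$ are at most $C+o(1)$. By \eqref{g2} and the boundedness of $\ddot d$, the integral of $\langle d(t)/\sqrt h\rangle^{-2}$ over $t_0\le|t|\le\ell$ is at most $C\sqrt h$. Lemma~\ref{lem_wp}(b) and \eqref{g2} now give
\be{other}
h^s\int_{t_0\le|t|\le\ell}|\langle f_k,Q(t)\rangle|\,\d t\le C(2\varkappa\cos\alpha)^s+o(1).
\ee

\smallskip
\emph{Step 5. Conclusion.} Combine \eqref{B0}, \eqref{main} and \eqref{other}, and apply Lemma~\ref{lem_wp}(b) to $\Phi_k-GA_\alpha$. Recalling the definition of $h$, we get
\be{G}
\limsup_{k\to\infty}|\zeta_k|_{y_k}^{-s}\big|\langle A_\alpha\cdot f_k,G^h_{y_k',\xi_k'}\rangle\big|\le C\varkappa^s.
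\ee
The sequence $(p_k,q_k)$ in \eqref{shift} was arbitrary. Hence \eqref{G} holds uniformly for $(p,q)$ in any compact set, with $C$ independent of that set.

Next, $|A_\alpha\cdot P_{\zeta_k}f_k(y_k)|=|\langle A_\alpha\cdot f_k,(\psi_k)^h_{y_k,h\zeta_k}\rangle|$, where $\hat\psi_k=\chi(\cdot/\sqrt{h\langle\zeta_k\rangle})$. The $\psi_k$ converge in $\mathcal S$ to some $\psi$, and by Lemma~\ref{lem_wp}(b) we may replace them by $\psi$. Expand $\psi$ by \eqref{gabor}. The packet $(G_{p,q})^h_{y_k,h\zeta_k}$ is a unimodular multiple of the packet in \eqref{G} with shift $(p,q)$. We use \eqref{G} for $|(p,q)|\le R$, and Lemma~\ref{lem_wp}(b) for the rest of the integral, which tends to $0$ in $\mathcal S$ as $R\to\infty$. The result is
\[
\limsup_{k\to\infty}|\zeta_k|_{y_k}^{-s}|A_\alpha\cdot P_{\zeta_k}f_k(y_k)|\le C\|V\|_{L^1}\varkappa^s.
\]
The three values of $\cos2\alpha$ are distinct, so the three vectors \eqref{A} form a basis of $\R^3$. This completes the proof.
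\end{proof}

\section{Proof of the main results}
The following theorem takes care of the low frequencies. It needs no geometric conditions.

\begin{theorem}\label{thm2}
Let $m_1$, $m_2$ be media, and let $f$ be a triple of distributions supported in $K$. Assume that either $f=m_1-m_2$, or $m_1=m_2$. If $B_f(u_1,u_2)=0$ for all waves $u_j$ in $m_j$ with data in $C_0^\infty(\R\times\Gamma)$, then $f=0$.
\end{theorem}

\begin{proof}
In the first case, the DN maps agree on $\R\times\Gamma$ by Lemma~\ref{lem_id}. By \cite{R1}, the local DN map determines the jets of $\rho$, $\lambda$, $\mu$ on $\Gamma$. The media also agree near $\bo\setminus K$. In both cases, we can therefore extend them smoothly to $\R^3$ so that they agree outside $\Omega$.

We treat the two cases together. If $\Phi(m)$ is a differential expression in $m$, write $\Phi_j=\Phi(m_j)$. Let $\delta\Phi=\Phi_1-\Phi_2$ in the first case, and let $\delta\Phi$ be the linearization of $\Phi$ at $m_1$, applied to $f$, in the second one. Then $\delta\Phi$ is supported in $K$, and $\delta(\Phi\Psi)=(\delta\Phi)\Psi_1+\Phi_2\,\delta\Psi$.

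\smallskip
\emph{Step 1. Time-harmonic solutions.} Translating $u_2$ in time, we see that the whole time convolution in \eqref{B} vanishes. Waves are bounded in time in each $C^r(\bar\Omega)$, so we can take the Laplace transform. For $z\notin[0,\infty)$, we get
\be{z}
\langle f_\lambda,\nabla\cdot v_1\,\nabla\cdot v_2\rangle+2\langle f_\mu,\d^sv_1:\d^sv_2\rangle-z\langle f_\rho,v_1\cdot v_2\rangle=0
\ee
for all $v_j\in C^\infty(\bar\Omega)$ which solve $(L_j+z\rho_j)v_j=0$ and have traces supported in $\Gamma$.

We remove the condition on the traces, as in \cite{AU}. Fix $v_1$, and view the left-hand side of \eqref{z} as a distribution $\mathcal F$, supported in $K$, acting on $v_2$. Let $\mathcal G(x,y)$ be the Dirichlet Green's matrix of $L_2+z\rho_2$; it is smooth on $\bar\Omega\times\bar\Omega$ off the diagonal. Then $W(y)=\mathcal F(\mathcal G(\cdot,y))$ solves $(L_2+z\rho_2)W=0$ in $\bar\Omega\setminus K$ and vanishes on $\bo\setminus K$. If the trace of the solution $v_2$ is supported in $\bo\setminus K$, then $\mathcal F(v_2)$ is, up to sign, the pairing of that trace with the traction of $W$. Thus $W$ has zero Cauchy data on $\Gamma\setminus K$. By unique continuation for the isotropic system with smooth coefficients \cite{Weck}, $W=0$ in each component of $\bar\Omega\setminus K$ which meets $\Gamma$. Every component of $\bo\setminus K$ meets $\Gamma$, because $\bo$ is connected and $K\cap\bo\subset\Gamma$. Hence $\mathcal F(v_2)=0$ for traces supported in $\bo\setminus K$. As $\Gamma$ and $\bo\setminus K$ cover $\bo$, this holds for all traces. Exchanging $v_1$ and $v_2$, we obtain \eqref{z} for all solutions in $C^\infty(\bar\Omega)$.

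\smallskip
\emph{Step 2. The limit identity.} Let $\kappa\notin[0,\infty)$ and $z=\kappa\tau$. Let $S_1\beta=0$ and $S_2^t\beta'=0$ in a cylinder containing $\bar\Omega$. Take $v_1$ from Lemma~\ref{lem_cgo} for $(m_1,\theta,\beta)$, and $v_2$ for $(m_2,-\theta,\beta')$, with $l$ large compared to the order of $f$. Thus $\sigma=-\nu_1^{-1}M_{+,1}\beta$ and $\sigma'=-\nu_2^{-1}M^t_{-,2}\beta'$. Since $\theta\cdot\theta=0$, we get, as $\tau\to\infty$,
\begin{align*}
\nabla\cdot v_1\,\nabla\cdot v_2&\to(\sigma+D\beta)(\sigma'-D\beta'),\qquad\quad\tau\,v_1\cdot v_2\to-\beta\sigma'-\beta'\sigma,\\
\textstyle\sum_{ij}\partial_iv_{1,j}\,\partial_iv_{2,j}&\to\beta'D\sigma-\beta D\sigma'+\sigma'D\beta-\sigma D\beta',\\
\textstyle\sum_{ij}\partial_iv_{1,j}\,\partial_jv_{2,i}&\to\beta'D\sigma-\beta D\sigma'+\sigma\sigma'-D\beta\,D\beta'.
\end{align*}
The sum of the last two left-hand sides is $2\,\d^sv_1:\d^sv_2$. The limit of \eqref{z} is therefore
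\[
\langle f_\lambda+f_\mu,(\sigma+D\beta)(\sigma'-D\beta')\rangle+2\langle f_\mu,\beta'D\sigma-\beta D\sigma'\rangle+\kappa\langle f_\rho,\beta\sigma'+\beta'\sigma\rangle=0.
\]
After an integration by parts, this reads $\langle\mathcal L_2(\delta\mathcal E)\mathcal R_1\beta,\beta'\rangle=0$, where
\[
\mathcal E=\begin{pmatrix}\nu&M_+\\M_-&D\circ\nu D\end{pmatrix},\qquad\mathcal R=\begin{pmatrix}-\nu^{-1}M_+\\1\end{pmatrix},\qquad\mathcal L=\big(-M_-\circ\nu^{-1},\ 1\big).
\]
We have $\mathcal E\mathcal R=(0,S)^T$, $\mathcal L\mathcal E=(0,S)$ and $S=\mathcal L\mathcal E\mathcal R$. The second entries of $\delta\mathcal L$ and $\delta\mathcal R$ vanish, so $\delta S=\mathcal L_2(\delta\mathcal E)\mathcal R_1$. Thus $\langle(\delta S)\beta,\beta'\rangle=0$.

We put $S$ in a normal form. Expanding \eqref{M}, we find
\begin{align*}
-S={}&2(D^2\circ\mu+\mu D^2)+4\mu D\circ\nu^{-1}D\circ\mu\\
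&+\kappa\big(D\circ\rho+\rho D+2\mu D\circ\rho\nu^{-1}+2\rho\nu^{-1}D\circ\mu\big)+\kappa^2\rho^2\nu^{-1}.
\end{align*}
The coefficient of $D^2$ is $J^2$, where $J=2\sqrt{\mu(\lambda+2\mu)/\nu}$. The part independent of $\kappa$ is symmetric, and the part linear in $\kappa$ is antisymmetric. It follows that $S=-J\,\mathcal T\circ J$, with
\be{T}
\mathcal T=D^2+\kappa pD+q,\qquad p=\frac{c_p^{-2}+c_s^{-2}}2,\qquad q=q_0+\frac\kappa2Dp+\frac{\kappa^2}{4c_p^2c_s^2}.
\ee
Here $q_0=-J^{-1}S(J^{-1})|_{\kappa=0}$ is a quadratic form in $\theta$. Both $\nu/\mu$ and $J/\sqrt\mu$ are functions of $c_p/c_s$, and therefore
\be{q0}
q_0=\frac{c_s^2}{2c_p^2}D^2\log\mu+\tilde q,
\ee
where $\tilde q$ is a polynomial in $D\log\mu$ whose coefficients depend only on $c_p/c_s$ and its derivatives. Setting $\phi=J_1\beta$ and $\phi'=J_2\beta'$, and using the product rule for $\delta$, we arrive at
\be{orth}
\langle(\delta\mathcal T)\phi,\phi'\rangle=0\quad\text{whenever}\quad\mathcal T_1\phi=0,\ \ \mathcal T_2^t\phi'=0.
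\ee

\smallskip
\emph{Step 3. The Liouville argument.} The equation $\mathcal T\phi=0$ is equivalent to
\[
D\Psi=\mathcal A\Psi,\qquad\Psi=\begin{pmatrix}\phi\\D\phi\end{pmatrix},\qquad\mathcal A=\begin{pmatrix}0&1\\-q&-\kappa p\end{pmatrix}.
\]
If $D\Psi'=-\mathcal A^T\Psi'$, then the second entry of $\Psi'$ is in the kernel of $\mathcal T^t$. By Lemma~\ref{lem_CR}, there are invertible solutions of $DF_j=\mathcal A_jF_j$ in a cylinder containing $\bar\Omega$, defined locally in $(x',\theta,\kappa)$ and smooth in all variables. Apply \eqref{orth} to the columns of $F_1$ and $(F_2^{-1})^T$, multiplied by powers of $w$ and by test functions of $x'$. We get
\[
\langle F_2^{-1}(\delta\mathcal A)F_1,\ w^j\psi(x')\rangle=0,\qquad j=0,1,\dots,
\]
for all test functions $\psi$. By continuity, this holds for all $\kappa\in\C$. Hence the convolution $Y$ of $F_2^{-1}(\delta\mathcal A)F_1$ with $(\pi w)^{-1}$, in the variable $w$, vanishes for $|w|>\max_K|w|$. Then $H=F_2YF_1^{-1}$ extends by zero to a solution of
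\be{H}
DH=\mathcal A_2H-H\mathcal A_1+\delta\mathcal A.
\ee
By section~\ref{sec_CR}, \eqref{H} has at most one solution vanishing for large $|w|$. The local solutions thus patch to a compactly supported distribution $H$ on $\R^3$, depending smoothly on $(\theta,\kappa)$. The coefficients of \eqref{H} are holomorphic in $(\theta,\kappa)$. The antiholomorphic derivatives of $H$ in these parameters then solve the homogeneous equation, and so they vanish. Uniqueness also gives
\[
H(t\theta,t\kappa)=\diag(1,t)\,H(\theta,\kappa)\,\diag(1,t^{-1}),\qquad t\in\C\setminus0.
\]
So $H_{11}$ is homogeneous of degree $0$ in $(\theta,\kappa)$, and $H_{12}$ is of degree $-1$. Pair them with a test function and expand in powers of $\kappa$. The coefficients are holomorphic and homogeneous on the punctured null cone. Such a function is constant if its degree is $0$, and vanishes if its degree is negative. To see this, pull it back to $\C^2\setminus0$ by $\theta=(z_1^2-z_2^2,\i(z_1^2+z_2^2),2z_1z_2)$ and use Hartogs' theorem.

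We conclude that $H_{12}=0$ and that $H_{11}$ is independent of $(\theta,\kappa)$. The first row of \eqref{H} gives $H_{21}=DH_{11}$ and $H_{22}=H_{11}$. At $\kappa=0$, the $(2,2)$ entry of \eqref{H} reads $DH_{22}=-H_{21}$. Hence $DH_{11}=0$, and $H_{11}=0$ because its support is compact. Thus $H=0$, and $\delta\mathcal A=0$ for all $(\theta,\kappa)$.

\smallskip
\emph{Step 4. The parameters.} By \eqref{T}, we now have $\delta p=0$, $\delta(c_p^{-2}c_s^{-2})=0$ and $\delta q_0=0$. Since $c_s<c_p$, the speeds are smooth functions of the sum and the product of $c_p^{-2}$ and $c_s^{-2}$. Therefore $\delta c_p=\delta c_s=0$. By \eqref{q0}, the compactly supported distribution $v=D\,\delta\log\mu$ then solves $Dv=Av$ with a smooth $A$. So $v=0$, and $\delta\log\mu=0$. The speeds and $\mu$ determine $\rho$ and $\lambda$, which gives $f=\delta m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
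Take $s$ from Proposition~\ref{prop}, and $N=s+2$. If (a) or (b) fails, then there are media $m_{1,k}$, $m_{2,k}$, equal outside $K$, with
\be{contra}
\|m_{1,k}-m_{2,k}\|_{H^{-N}}>k\,\|\Lambda_{1,k}-\Lambda_{2,k}\|_{a,2k}.
\ee
In case (a), we can choose them with $\|m_{j,k}-m\|_{C^k}\le1/k$. In case (b), $m_{1,k}=m$, and along a subsequence, $m_{2,k}\to m_2\in\mathcal M$. Waves with fixed data depend continuously on the medium, in $C^\infty$ on bounded time intervals. The left-hand side of \eqref{contra} is bounded, so Lemma~\ref{lem_id} and the time invariance of $\Lambda$ show that $B_{m-m_2}$ vanishes on all waves with data in $C_0^\infty(\R\times\Gamma)$. By Theorem~\ref{thm2}, $m_2=m$. In both cases, therefore, $m_{j,k}\to m$ in $C^\infty(\bar\Omega)$.

Set $f_k=(m_{1,k}-m_{2,k})/\|m_{1,k}-m_{2,k}\|_s$. By \eqref{contra} and Lemmas \ref{lem_id} and \ref{lem_wp}(a), \eqref{small} holds with $\eps_k=C/k$. Since $\|f_k\|_s=1$, there are $y_k$, $\zeta_k$ with
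\be{half}
|P_{\zeta_k}f_k(y_k)|\ge\tfrac12(1+|\zeta_k|_{y_k})^s.
\ee
By Proposition~\ref{prop}, the sequence $\zeta_k$ is bounded. The $f_k$ are supported in $K$ and bounded in $H^{-N}$, so \eqref{half} forces $y_k$ to be bounded as well. Along a subsequence, $(y_k,\zeta_k)$ converges and $f_k\to f$ in $H^{-N-1}$. By \eqref{half}, $f\ne0$. On the other hand, the limit of \eqref{small} shows that $f$ satisfies the assumptions of Theorem~\ref{thm2} with $m_1=m_2=m$. Thus $f=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
By Lemma~\ref{lem_nt} below, Theorem~\ref{thm1}(b) applies with $K=\bar\Omega$. For the H\"older estimate, interpolate between \eqref{lip} and the bound for $\mathcal M$ in $H^k(\Omega)$, with $k$ large, and use the Sobolev embedding.
\end{proof}

\section{Non-trapping speeds and waveguides}\label{sec_ex}
We finish with classes of media satisfying Definition~\ref{def1}. The first one uses backscattering only.

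\begin{lemma}\label{lem_nt}
Let $\gamma$ be the geodesic issued from $y\in\bar\Omega$ in the direction $n$, and let $\ell_0=\sup\{\ell\ge0;\ \gamma([-\ell,\ell])\subset\bar\Omega\}$. If $\ell_0<\infty$ and $\gamma([-\ell_0,\ell_0])\cap\bo\subset\Gamma$, then $(y,n)$ is visible from $\Gamma$. In particular, if $c_p$ is non-trapping, then $\bar\Omega$ is visible from $\bo$.
\end{lemma}

\begin{proof}
Reversing $\gamma$ if needed, we can find $\ell>\ell_0$, as close to $\ell_0$ as we wish, with $\gamma(-\ell)\notin\bar\Omega$. If $\gamma$ is periodic, then its least period exceeds $2\ell_0$, since $\gamma$ does not stay in $\bar\Omega$. We can thus choose $\ell$ so that $\gamma([-\ell,\ell])$ misses $\bo\setminus\Gamma$ and $\gamma$ has no period in $(0,2\ell]$. Take $\gamma_1=\gamma_2=\gamma$. Then (i) and (ii) hold. If (iii) failed at some $t\ne0$, we would have $\gamma(t)=\gamma(-t)$ and $\dot\gamma(t)=\dot\gamma(-t)$, and $2|t|$ would be a period.
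\end{proof}

If $\bo$ is strictly convex with respect to $g$ at $y\in\Gamma$, then $\ell_0=0$ for all directions at $y$. Visibility is an open condition, by Step~1 in the proof of Proposition~\ref{prop}. Therefore, a neighborhood of $y$ in $\bar\Omega$ is visible from $\Gamma$, however small $\Gamma$ is.

Now let $\Omega$ be the ball $|x|<R$, and let $c_p=c_p(r)$, $r=|x|$. The Herglotz condition $\partial_r(r/c_p)>0$ gives the standard example of a convex foliation \cite{SUV}, and it implies that $c_p$ is non-trapping. It fails in a waveguide, or a low velocity zone. There are closed geodesics then, no strictly convex foliation of $\bar\Omega$ exists, and the travel times do not determine the speed \cite{GM}. The next lemma places no bound on $\partial_rc_p$, so Theorem~\ref{thm1} covers some media of this kind.

\begin{lemma}
Let $0<r_0<R$. There is $\eps>0$ such that $\bar\Omega$ is visible from $\bo$ for every smooth radial $c_p$ with $|c_p-1|\le\eps$ which equals $1$ for $|r-r_0|\ge\eps$.
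\end{lemma}

\begin{proof}
Let $(y,n)\in\bar\Omega\times S^2$. The set of unit $v$ with $|y\times v|=r_0$ is nowhere dense in $S^2$. So there is a unit $v_1$ with $v_1\cdot n\ne0$ such that neither $v_1$ nor $v_2=2(v_1\cdot n)n-v_1$ belongs to that set. By compactness, we can arrange that $|v_1+v_2|\ge\delta$ and $\big||y\times v_j|-r_0\big|\ge\delta$, with $\delta>0$ independent of $(y,n)$. Let $\gamma_j$ be issued from $y$ in the direction $v_j$. Then (ii) holds.

By Snell's law, $|x\times v|/c_p$ is constant along $\gamma_j$, where $v$ is the Euclidean unit tangent. For small $\eps$, that constant differs from $r_0$ by at least $\delta/2$. If it is greater than $r_0$, then $\gamma_j$ misses the shell $|r-r_0|\le\eps$ and is a straight line. If it is smaller, then $\gamma_j$ crosses the shell at most twice, at angles bounded away from zero. Each crossing takes time $O(\eps)$, and it changes the angle between $v$ and $x$ by $O(\eps)$. Since $\gamma_j$ lies in a plane through the origin, we get $\dot\gamma_j(t)=v_j+O(\eps)$ for all $t$, in either case. Hence (i) holds with $\ell=3R$. Finally, $\gamma_1(t)-\gamma_2(-t)=t(v_1+v_2+O(\eps))$ vanishes only for $t=0$, which gives (iii).
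\end{proof}

\end{document}
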